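\documentclass[11pt]{amsproc}
\usepackage{amssymb,amsthm,amsmath,enumerate,anysize,times,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\PSp}{\mathsf{PSp}}
\newcommand{\GO}{\mathsf{O}}
\newcommand{\POm}{\mathsf{P}\Omega}
\newcommand{\eps}{\varepsilon}

\title[Point-primitive generalised hexagons and octagons]{Almost all point-primitive generalised hexagons and octagons are classical}
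\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bamberg, Glasby, Popiel, Praeger and Schneider proved that a group acting primitively on the points of a finite thick generalised hexagon or octagon is almost simple of Lie type.
We show that, with at most finitely many exceptions, the hexagon or octagon is itself classical.
Nothing is assumed about the action on lines or flags, and there are no exceptions when a point stabiliser is parabolic.
The main tool is an analogue of Baer's theorem on involutions of projective planes, which shows in particular that every involution of a finite thick generalised hexagon or octagon fixes a flag.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{generalised $r$-gon} is a point--line geometry whose incidence graph has diameter $r$ and girth $2r$. It is \emph{thick} if every vertex of this graph has at least three neighbours.
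The known finite thick generalised hexagons and octagons are the buildings of the groups $\mathsf{G}_2(q)$, ${}^3\mathsf{D}_4(q)$ and ${}^2\mathsf{F}_4(q)$ and their duals. We call these \emph{classical}.
Each has a point-primitive automorphism group, and it is natural to conjecture that no other finite thick hexagon or octagon does.

Buekenhout and Van Maldeghem~\cite{BvM94} proved this under the stronger assumption of distance-transitivity.
Schneider and Van Maldeghem~\cite{SvM} showed that a flag-transitive group that is primitive on both points and lines is almost simple of Lie type, and their hypotheses were later weakened as follows.

\begin{theorem}[Bamberg et al.~{\cite[Theorem~1.2]{BGPPS}}]\label{thm:old}
A point-primitive group of automorphisms of a finite thick generalised hexagon or octagon is almost simple of Lie type.
\end{theorem}

Subsequent work has treated particular socles.
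Morgan and Popiel~\cite{MP} excluded the Suzuki and small Ree groups, and showed that socle ${}^2\mathsf{F}_4(q)$ gives only the classical octagons.
Glasby, Pierro and Praeger~\cite{GPP} showed that for socle $\PSL_n(q)$ the stabiliser of a point is not the stabiliser of a subspace. They also report work of Pierro and Popiel on $\mathsf{G}_2(q)'$.
We treat all socles and all point stabilisers, and we determine the geometry as well as the group.

\begin{theorem}\label{thm:main}
There is an absolute constant $v_0$ with the following property.
Let $\cS$ be a finite thick generalised hexagon or octagon with more than $v_0$ points, and suppose that $G\le\Aut(\cS)$ is point-primitive.
Then $\cS$ is classical, and $\soc(G)$ is the associated group $\mathsf{G}_2(q)$, ${}^3\mathsf{D}_4(q)$ or ${}^2\mathsf{F}_4(q)$.
\end{theorem}

Thus the conjecture has at most finitely many counterexamples.
We do not prove that it has none, and we have not computed $v_0$.
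The next two results, which are used in the proof, hold with no restriction on size.
The first solves Problem~1 of~\cite{GPP}.
In it, the socle is understood to have its usual $BN$-pair; the four small derived groups such as $\mathsf{G}_2(2)'$ are Atlas groups, for which see~\cite{BvM93}.

\begin{theorem}\label{thm:parabolic}
Let $\cS$ be a finite thick generalised hexagon or octagon, and let $G\le\Aut(\cS)$ be point-primitive with socle $T$.
If the stabiliser in $T$ of a point is parabolic, then $T$ is $\mathsf{G}_2(q)$, ${}^3\mathsf{D}_4(q)$ or ${}^2\mathsf{F}_4(q)$, and $\cS$ is the building of $T$ or its dual.
\end{theorem}

\begin{theorem}\label{thm:flag}
Every automorphism of order $2$ of a finite thick generalised hexagon or octagon fixes a flag.
\end{theorem}

It follows from Parkinson et al.~\cite{PTVM} that an involution fixes a point \emph{or} a line.
Knowing that it fixes a point is what allows us to handle small point stabilisers without flag-transitivity.
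Theorem~\ref{thm:flag} is proved by computing a trace in two ways.
One is the eigenvalue method of Benson and Higman, applied to hexagons and octagons in~\cite{TTVM}.
The other uses the Brauer quotient of a $2$-permutation module (see Brou\'e~\cite{Broue}).
Compare also Ishida's recent exclusion of involutions from the missing Moore graph~\cite{Ishida}.

Theorem~\ref{thm:main} is then proved by counting the fixed points of involutions, elements of order $4$ and root elements.
This is modelled on Kantor's use of Baer involutions in projective planes~\cite{Kantor}, and on the use of fixed-point bounds for generalised quadrangles in~\cite{BPP,BFL}.
It depends on the Classification of Finite Simple Groups, through Theorem~\ref{thm:old} and the known results on maximal subgroups.
Combining it with the recent theorem of Burness, Feng and Lu~\cite{BFL} on quadrangles gives the following.

\begin{corollary}\label{cor:main}
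Only finitely many non-classical finite thick generalised $r$-gons with $r\ge4$ admit a flag-transitive group that is primitive on points and on lines.
\end{corollary}

\section{Background}\label{s:background}

Throughout, $\cS$ is a finite thick generalised $2d$-gon with $d\in\{3,4\}$, point set $\cP$ and order $(s,t)$. Thus lines have $s+1$ points, and points are on $t+1$ lines.
Distances are measured in the incidence graph. Elements at distance $2d$ are \emph{opposite}, and $x\sim y$ means that $x$ and $y$ are distinct collinear points.
Write $v=|\cP|$ and $u=\sqrt{st}$. The following facts are in~\cite[Chapter~1]{VM}.
\begin{itemize}
\item[(PH)] If $d=3$ then $st$ is a square, $s\le t^3$, $t\le s^3$, and $v=(s+1)(s^2t^2+st+1)$.
\item[(PO)] If $d=4$ then $2st$ is a square, $s\le t^2$, $t\le s^2$, and $v=(s+1)(st+1)(s^2t^2+1)$.
\end{itemize}
In particular $v/(s+1)$ is odd, and it equals the number of lines divided by $t+1$.
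We write $a\ll b$ if $a/b$ is bounded above by an absolute constant, and $a\asymp b$ if $a\ll b\ll a$. Then $v\asymp s^dt^{d-1}$, and
\begin{equation}\label{eq:sizes}
s\ll v^{3/11},\qquad st\ll v^{4/9},\qquad \min(s,t)\gg v^{1/11}.
\end{equation}

Let $A_j$ be the adjacency matrix of the relation `distance $2j$' on $\cP$, and put $X=A_1+(t+1)I$.
The collinearity graph is distance-regular~\cite[Section~6.5]{BCN}. We have $A_1^2=A_2+(s-1)A_1+s(t+1)I$, and if $d=4$ then $A_1A_2=A_3+(s-1)A_2+stA_1$.
The eigenvalues of $X$ are $(s+1)(t+1)$, which is simple, $0$, and the roots of
\[
\varphi(z)=\begin{cases}(z-s-t)^2-st&\text{if }d=3,\\ (z-s-t)\bigl((z-s-t)^2-2st\bigr)&\text{if }d=4.\end{cases}
\]
The relations above give
\begin{equation}\label{eq:phi}
\varphi(X)=\begin{cases}A_2-(s-1)A_1+(s^2-s+1)I&\text{if }d=3,\\ A_3-(s-1)A_2+(s^2-s+1)A_1-(s-1)(s^2+1)I&\text{if }d=4.\end{cases}
\end{equation}

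The set $F$ of points and lines fixed by an automorphism is \emph{convex}: it contains the geodesic between any two of its non-opposite elements.
So $F$ is connected if it contains a flag.
Call an element of $F$ \emph{thick} if it has at least three neighbours in $F$.
By convexity and the structure theorem for weak polygons~\cite[Sections~1.5 and~1.6]{VM}, $F$ is one of the following.
\begin{itemize}
\item[(F1)] A possibly empty set of pairwise opposite points, or of pairwise opposite lines.
\item[(F2)] A tree of diameter at most $2d$ containing a flag.
\item[(F3)] An ordinary $2d$-gon, a weak subpolygon with exactly two thick elements (which are opposite), or a complete bipartite graph with each edge subdivided into $d$ edges.
\item[(F4)] Up to duality, the \emph{double} of a thick generalised $d$-gon $\Pi$. The points of the double are the flags of $\Pi$, and its lines are the points and lines of $\Pi$.
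\item[(F5)] A thick subpolygon.
\end{itemize}

\begin{lemma}[{\cite[Lemma~2.1]{BGPPS}}]\label{lem:diamond}
Let $x\in\cP$ and $g,g'\in\Aut(\cS)$.
\begin{enumerate}[{\rm(i)}]
\item If $g$ moves $x$ and fixes two distinct points collinear with $x$, then these three points lie on a line.
\item If $g$ and $g'$ commute, $x\sim xg$, $x\sim xg'$ and $xgg'\ne x$, then $x$, $xg$ and $xg'$ lie on a line.
\end{enumerate}
\end{lemma}

Part~(i) of the next lemma is a crude form of an inequality that goes back to Thas~\cite{Thas}.

\begin{lemma}\label{lem:bounds}
\begin{enumerate}[{\rm(i)}]
\item A proper subpolygon of order $(s',t')$, where $s',t'\ge1$, has $s't'\ll u$.
\item A nontrivial automorphism fixes $\ll v^{7/11}$ points.
\item A proper thick subpolygon has $\ll v^{11/19}$ points.
\item The point orbits of an abelian group of automorphisms have length $\ll v^{10/11}$.
\end{enumerate}
\end{lemma}

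\begin{proof}
(i) Let $F$ be the subpolygon, with $f$ points.
Suppose first that $s'>(s-1)/2$ and $t'>(t-1)/2$, so that $f\gg v$. By duality we may assume that $t'<t$.
By convexity, the lines outside $F$ that meet $F$ carry $f(t-t')s$ distinct points outside $F$. Hence $s\ll1$, and there is nothing to prove.
So, by duality again, we may assume that $s'\le(s-1)/2$.

The matrices $A_0,\dots,A_d$ have a common eigenspace on which their eigenvalues $a_0,\dots,a_d$ are
\[
1,\ s-1-u,\ -(s-1)u-s,\ su\quad(d=3),\qquad 1,\ s-1,\ -s(t+1),\ -(s-1)st,\ s^2t\quad(d=4).
\]
Let $k_j$ be the valency of $A_j$, and let $k_j'$ be its analogue for $F$.
The projection onto this eigenspace is a positive multiple of $\sum_j(a_j/k_j)A_j$. Evaluating it on the characteristic vector of $F$ gives $\sum_ja_jk_j'/k_j\ge0$.
Put $\eta=s't'/u$ and $\gamma=(1+1/t')/(1+1/t)\ge1$.
Then $k_j'/k_j=\gamma(\eta/u)^j$ for $0<j<d$, and $k_d'/k_d=(\eta/u)^{d-1}s'/s$. The inequality becomes
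\[
\frac{(\gamma(s-1)-s')\eta^{d-1}-\gamma(s-1)\eta}{u}\le
\begin{cases}1-\gamma\eta-\gamma\eta^2/t&\text{if }d=3,\\ 1-\gamma(1+1/t)\eta^2&\text{if }d=4.\end{cases}
\]
If $\eta\ge1$ then the right side is negative, so $\eta^{d-2}<2$.

(ii) Let $F$ be the fixed structure, with $f$ points. By (PH) and (PO) it suffices to show that $f\ll s^2t^{d-2}$.
This holds for a tree, which lies within distance $d$ of one of its vertices.
Suppose that no point of $F$ is thick. By convexity, the paths of length $d-1$ that leave a point of $F$ along a line outside $F$ have distinct ends, and counting them gives the bound.
This covers (F1).
For $d=4$ it covers (F3) and (F4) as well: either no point is thick, or no line is thick, and in the latter case the dual count applies and $F$ has no more points than lines.
For $d=3$, case (F3) has $f\ll st$.
In the remaining cases $F$ has an order $(s',t')$ and $f\asymp s'(s't')^{d-1}$, so the bound follows from~(i).

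(iii) By (i), we have $f\ll s'u^{d-1}$, whereas $v\gg s'u^{2d-2}$.
Also $s'\le t'^{\,3}$, so $s'\ll u^{3/4}$. Hence $f^{19}\ll v^{11}$.

(iv) Let $O$ be an orbit, and let $x\in O$.
By Lemma~\ref{lem:diamond}(ii), either the neighbours of $x$ in $O$ lie on one line through $x$, or there are just two of them.
So $O$ induces a subgraph of valency at most $s$.
The least eigenvalue of $A_1$ is $-t-1$, so $s\ge(s+1)(t+1)|O|/v-(t+1)$.
Thus $|O|\ll v/\min(s,t)$, and \eqref{eq:sizes} applies.
\end{proof}

\section{Involutions}\label{s:involutions}

In this section $\theta\in\Aut(\cS)$ is an involution. Its fixed structure $F$ has $f$ points, $f_L$ lines and $f_F$ flags.
Let $\alpha_j$ be the number of points $x$ at distance $2j$ from $x\theta$.
If $j<d$ then $\theta$ fixes the midpoint of the geodesic from $x$ to $x\theta$. Counting outwards from the midpoint gives
\[
\alpha_0=f,\qquad\alpha_1=(s+1)f_L-f_F,\qquad\alpha_2=s\bigl((t+1)f-f_F\bigr),\qquad\alpha_3=st\alpha_1\ \text{ if }d=4.
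\]
Let $c$ be the trace of $\theta$ on $\ker X$. By~\eqref{eq:phi}, the trace of $\theta\varphi(X)$ gives, for $d=3$ and $d=4$ respectively,
\begin{align}
\alpha_2-(s-1)\alpha_1+(s^2-s+1)\alpha_0&=s^2t^2+st+1+c(s^2+st+t^2),\label{eq:H}\\
\alpha_3-(s-1)\alpha_2+(s^2-s+1)\alpha_1-(s-1)(s^2+1)\alpha_0&=(st+1)(s^2t^2+1)-c(s+t)(s^2+t^2).\label{eq:O}
\end{align}
The integrality of $c$ only yields a congruence. The next lemma determines $c$ exactly.

\begin{lemma}\label{lem:trace}
Suppose that $t$ is odd, and let $A_F$ be the adjacency matrix over $\mathbb{F}_2$ of the collinearity graph on the fixed points.
Then $c+1$ is the algebraic multiplicity of $0$ as an eigenvalue of $A_F$.
\end{lemma}

\begin{proof}
Put $\psi(z)=z(z-(s+1)(t+1))$. Modulo $2$ we have $\psi(z)\equiv z^2$ and $\varphi(z)\equiv(z+1)^{d-1}$; for $d=4$, note that $s$ is even by (PO).
So the permutation module $\mathbb{Z}_2\cP$ over the $2$-adic integers is the direct sum of $M_0=\ker\psi(X)$ and $M_1=\ker\varphi(X)$.
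The trace of $\theta$ on $M_0$ is $c+1$.

For a $\mathbb{Z}_2\langle\theta\rangle$-module $M$, put $\widehat M=M^\theta/M(1+\theta)$, where $M^\theta$ is the submodule of fixed vectors.
Then $\widehat{\mathbb{Z}_2\cP}=\widehat{M_0}\oplus\widehat{M_1}$ is the $\mathbb{F}_2$-space on the fixed points, and $X$ acts on it as $A_F$.
This action is nilpotent on $\widehat{M_0}$ and invertible on $\widehat{M_1}$, so the multiplicity in question is $\dim\widehat{M_0}$.
By the Krull--Schmidt theorem, $M_0$ is a direct sum of trivial and regular modules.
The number of trivial summands equals both $\dim\widehat{M_0}$ and the trace of $\theta$ on $M_0$.
\end{proof}

\begin{lemma}\label{lem:parity}
Suppose that $d=4$ and $t$ is odd. If a fixed point $x$ lies on a line that is not fixed, then at least $s^2t$ fixed points are opposite $x$.
\end{lemma}

\begin{proof}
Let $m>0$ be the number of non-fixed lines on $x$.
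There are $ms^2t$ points $z$ reached from $x$ by a path of length $4$ starting along such a line.
Each is opposite $z\theta$. The involution $\theta$ permutes the $t+1$ geodesics between $z$ and $z\theta$, and it preserves the one through $x$.
As $t+1$ is even, it preserves another, whose midpoint $y$ is a fixed point opposite $x$.
The point $z$ is the midpoint of a geodesic from $x$ to $y$ that starts along a non-fixed line, so each $y$ arises from at most $m$ points $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
Suppose that $\theta$ fixes no flag. Then (F1) holds, and by duality we may assume that no line is fixed.
The number of lines is therefore even, so $t$ is odd.
We have $A_F=0$, so $c=f-1$ by Lemma~\ref{lem:trace}. Also $\alpha_1=0$ and $\alpha_2=s(t+1)f$.

If $d=3$ then \eqref{eq:H} reduces to $(1-t^2)f=(s^2-1)(t^2-1)$, which is absurd.
If $d=4$ then \eqref{eq:O}, after division by $t+1$, reduces to
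\[
(f-1)(st+t^2-t+1)=s^2\bigl(s(t^2-t+1)+t\bigr).
\]
Thus $f>0$, and Lemma~\ref{lem:parity} gives $f-1\ge s^2t$. It follows that $s(1-t)\ge t^2(t-1)$, which is also absurd.
\end{proof}

The same method restricts the other possibilities for $F$.

\begin{proposition}\label{prop:inv}
One of the following holds.
\begin{enumerate}[{\rm(a)}]
\item The centraliser of $\theta$ in $\Aut(\cS)$ preserves a nonempty set of $\ll v^{3/11}$ fixed points.
\item $F$ is a thick subpolygon, and $f\ll v^{11/19}$.
\item $d=3$, $F$ is the double of a projective plane or its dual, and $f\asymp v^{6/11}$ or $f\asymp v^{4/9}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Theorem~\ref{thm:flag} excludes (F1), and (F5) gives (b) by Lemma~\ref{lem:bounds}(iii).
In case (F2), the centraliser fixes a vertex at the centre of the tree. Take this vertex if it is a point, and the fixed points on it if it is a line.
In case (F3), $F$ has a point and a line of valency $2$, so $s$ and $t$ are odd and $d=3$.
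Take the thick points of $F$ if there are any, and otherwise the fixed points on the two thick lines, or all six points if $F$ is an ordinary hexagon.
Each of these sets has at most $2(s+1)$ points, so (a) holds by~\eqref{eq:sizes}.

Now let $F$ be the double of $\Pi$. Then $t$ is odd and $f_F=2f$. Moreover $A_F\equiv NN^{\top}\pmod2$, where $N$ is the point--line incidence matrix of $F$.

Suppose that $\Pi$ is a plane of order $k$, so that $f=(k+1)(k^2+k+1)$ and $f_L=2(k^2+k+1)$.
The eigenvalues of $NN^\top$ are $2(k+1)$ once, $0$ with multiplicity $k^3$, and the roots of $(z-k-1)^2-k\equiv z^2+1\pmod 2$.
Hence $c=k^3$, and \eqref{eq:H} simplifies to
\[
(s^2+k^3)(t^2+1)=2k(k+1)st.
\]
This gives $st\ll k^2$ and $k\ll s/t$. As $s\le t^3$, we obtain $s\asymp t^3$ and $k\asymp t^2$, so $f\asymp t^6$ and $v\asymp t^{11}$.
In the dual case, $t\asymp s^3$ and $k\asymp s^2$, so $f\asymp k^2\asymp s^4$ and $v\asymp s^9$. Thus (c) holds.

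Finally, suppose that $\Pi$ is a quadrangle of order $(s_1,s_2)$. Then $s$ is even, and hence so are $s_1$ and $s_2$.
So $N^\top N\equiv I+B\pmod 2$, where $B$ is the adjacency matrix of the incidence graph of $\Pi$.
The eigenvalues of $B$ are $\pm\sqrt{(s_1+1)(s_2+1)}$, once each, together with $\pm\sqrt{s_1+s_2}$ and $0$.
Thus $0$ has multiplicity $2$ for $N^\top N$ modulo $2$, and multiplicity $f-f_L+2$ for $A_F$.
Hence $c=f-f_L+1=s_1^2s_2^2$, which is the number of points of $F$ opposite a given one.
The left side of \eqref{eq:O} equals $(s+1)(s^2+st-s+1)(1-c)$, and division by $t-1$ yields
\[
c(st+t^2+t+1)=s^2\bigl(s(t^2+t+1)+t\bigr).
\]
Lemma~\ref{lem:parity} gives $c\ge s^2t$, whence $s\ge t^2$. By (PO), $s=t^2$ is odd, a contradiction. The dual case is excluded in the same way.
\end{proof}

\begin{corollary}\label{cor:four}
Suppose that {\rm(b)} or {\rm(c)} holds. Let $K\le\Aut(\cS)$ be a perfect group centralising $\theta$, and let $\rho\in K$ satisfy $\rho^2=\theta$ and act nontrivially on $F$.
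Then the centraliser of $\rho$ preserves a nonempty set of $\ll f^{11/19}$ points fixed by $\rho$.
\end{corollary}

\begin{proof}
In case (b), apply Proposition~\ref{prop:inv} to the involution that $\rho$ induces on $F$.
In case (c), $K$ is perfect, so it acts on the plane by collineations. By Baer's theorem~\cite{Baer}, $\rho$ induces a Baer involution or a perspectivity.
A Baer involution fixes $\asymp f^{1/2}$ points of $F$.
For a perspectivity, take the $\ll f^{1/3}$ points of $F$ that are equal to, or incident in $F$ with, the centre or the axis.
\end{proof}

\section{The proof}\label{s:proof}

We now work under the following hypothesis.

\begin{hypothesis}\label{hyp}
The group $G\le\Aut(\cS)$ is primitive on $\cP$, and $T=\soc(G)$ is a simple group of Lie type over $\mathbb{F}_q$, of characteristic $p$. We fix $x\in\cP$ and put $H=T_x$.
\end{hypothesis}

Note that $T$ is transitive on $\cP$, and so fixes no line.
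Parabolic stabilisers are treated in Section~\ref{ss:parabolic}.
For the others, Section~\ref{ss:rank} bounds the rank and shows that $p$ is odd, and Section~\ref{ss:tests} turns the results above into inequalities between dimensions.
These are applied in Sections~\ref{ss:small}--\ref{ss:exceptional}.

\subsection{Parabolic point stabiliser}\label{ss:parabolic}

Let $\Delta$ be the building of $T$, with type set $S$ and Coxeter matrix $(m_{jk})$, and suppose that $H$ is parabolic of type $S\setminus J$.
By primitivity, $G$ permutes $J$ transitively. We identify $\cP$ with the set of residues of type $S\setminus J$.
For $j\in J$, the chambers of a $j$-panel $\pi$ lie in distinct points, and $T_\pi$ is $2$-transitive on these points.
Recall that pairwise collinear points of $\cS$ lie on a line, and that non-collinear points have at most one common neighbour.
The argument has three steps.

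\begin{enumerate}[(i)]
\item \emph{For $j\in J$, the points meeting a $j$-panel $\pi$ lie on a line $L(\pi)$. Every line through a point $y$ is $L(\pi)$ for some such panel meeting $y$.}

Let $z\sim y$, and choose chambers $C\in z$ and $C'\in y$ as close as possible.
A minimal gallery from $C$ to $C'$ begins with a type $k\in J$ and ends with a type $j\in J$.
Let $\pi$ be the $j$-panel of $C'$, and let $C_0\in\pi$ be the penultimate chamber of the gallery.
Let $y'$ be the point containing a third chamber of $\pi$.
The group $T_C$ is transitive on the chambers at a given Weyl distance from $C$, so $z\sim y'$.

If $C=C_0$, then $y\sim y'$ by $2$-transitivity, and so $z,y,y'$ lie on a line.
Otherwise, in an apartment containing the gallery, take the root that is bounded by the wall through the $k$-panel of $C$ and does not contain $C$.
It contains $C_0$ and $C'$, so its root group fixes $\pi$ pointwise.
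This group moves $C$ within its $k$-panel, and hence moves $z$. By Lemma~\ref{lem:diamond}(i), $z,y,y'$ again lie on a line.
By $2$-transitivity, this line contains every point meeting $\pi$.
Since $G$ is transitive on the panels with types in $J$, the claim follows.

\item \emph{Fix a chamber $C\in x$. For $j\in J$, let $L_j=L(\pi_j)$, where $\pi_j$ is the $j$-panel of $C$.
Then $T_{L_j}$ is a standard parabolic subgroup, whose type contains $j$, every $k$ with $m_{jk}=2$, and every $k\notin J$ with $m_{jk}\le4$.}

The group $T_{L_j}$ contains $T_{\pi_j}$, so it is a standard parabolic subgroup and its type contains $j$.
Let $k$ be as stated, and consider the points meeting the $\{j,k\}$-residue of $C$.
With the lines given by (i), they form a single line, a grid, a projective plane or a generalised quadrangle.
So any two of them are collinear or have two common neighbours.
They are therefore pairwise collinear in $\cS$, and they all lie on $L_j$. Hence the stabiliser of the residue fixes $L_j$.

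\item \emph{Conclusion.}

Since $T_{L_j}\ne T$, step (ii) leaves two possibilities.
The first is that $J=\{j,k\}$ consists of two adjacent nodes.
Then $H$ fixes $L_j$ and $L_k$, by (ii). As $H$ is transitive on the chambers of $x$, step (i) shows that these are the only lines through $x$. This contradicts thickness.

The second is that $S=\{j,k\}$, $J=\{j\}$ and $m_{jk}\in\{6,8\}$.
Then $T_{L(\pi)}=T_\pi$ for every $j$-panel $\pi$, so the map $\pi\mapsto L(\pi)$ is injective.
By (i) it is surjective, and $y$ lies on $L(\pi)$ if and only if $y$ meets $\pi$. Thus $\cS$ is $\Delta$ or its dual.
\end{enumerate}

This proves Theorem~\ref{thm:parabolic}.

\subsection{The rank and the characteristic}\label{ss:rank}

From now on $H$ is not parabolic. By the Borel--Tits theorem and the maximality of $G_x$, we have $O_p(H)=1$.
For $y\in H$, the $C_T(y)$-orbit of $x$ has length
\begin{equation}\label{eq:orbit}
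|C_T(y):C_H(y)|=v\,|y^H|/|y^T|.
\end{equation}
More generally, the orbits of $C_T(y)$ on the fixed points of $y$ correspond to the $H$-classes in $y^T\cap H$, and their lengths are given by the same formula.

\begin{lemma}\label{lem:rank}
The Lie rank of $T$ is bounded.
\end{lemma}

\begin{proof}
Let $T$ be classical of dimension $n$.
It has an involution $\theta$ with $|\theta^T|\ll q^{4n}$: a long root element if $p=2$, and an element with a $2$-dimensional $(-1)$-eigenspace if $p$ is odd.
By Theorem~\ref{thm:flag} we may assume that $\theta\in H$. Then \eqref{eq:orbit} and Lemma~\ref{lem:bounds}(ii) give $v\ll q^{11n}$.

We apply Aschbacher's theorem and the orders of the geometric subgroups~\cite{KL}.
A maximal subgroup that is not geometric has order less than $q^{6n}$, or has alternating socle of degree at most $n+2$~\cite{Liebeck}.
So, for large $n$, either $H$ stabilises a non-degenerate subspace of bounded dimension, a non-singular $1$-space, or a decomposition with one summand of bounded dimension; or $p=2$ and $H=\GO_n^\pm(q)<\Sp_n(q)$.
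In each case $H$ contains a naturally embedded classical group of dimension $n-O(1)$. A long root element $y$ of that group has $|y^T|/|y^H|\le q^{O(1)}$.
Lemma~\ref{lem:bounds}(ii) now gives $v\le q^{O(1)}$. But $v\gg q^{n-2}$, so $n$ is bounded.
\end{proof}

The next lemma extends the comparison of $v$ with its $p$-part $v_p$ that was used in~\cite{MP}.

\begin{lemma}\label{lem:ppart}
We have $v\ll v_p^3$. In particular, if $p=2$ then $v$ is bounded.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:rank}, the fact that $O_p(H)=1$, and the theorem of Larsen and Pink~\cite[Theorem~0.2]{LP}.
These show that $H$ has a normal subgroup $H_1$ of bounded index that is an extension of an abelian $p'$-group by a direct product of boundedly many simple groups of Lie type, of characteristic $p$ and bounded rank.
If $Y$ is a simple group of Lie type of bounded rank, with Sylow $p$-subgroup $R$, then $|Y|\asymp|R|^2|R:R'|$. Indeed, apart from a few small fields, $R/R'$ is the product of the simple root groups.

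Let $Q\le U$ be Sylow $p$-subgroups of $H_1$ and $T$.
Then $|H|\gg|Q|^2|Q:Q'|$ and $|T|\ll|U|^2|U:U'|$, while $|U:U'|\le|U:Q||Q:Q'|$.
Hence $v\ll|U:Q|^3\ll v_p^3$.
If $p=2$ then $v_p$ divides $s+1$, so $v\ll v^{9/11}$ by~\eqref{eq:sizes}.
\end{proof}

\subsection{Fixed-point tests}\label{ss:tests}

In Sections~\ref{ss:tests}--\ref{ss:exceptional} we suppose, towards a contradiction, that the following holds.

\begin{hypothesis}\label{hyp:seq}
We have a sequence of pairs $(\cS,G)$ satisfying Hypothesis~\ref{hyp}, with $q\to\infty$.
The Lie type of $T$ is fixed and is not ${}^2\mathsf{G}_2$, the characteristic is odd, and $H$ is not parabolic.
\end{hypothesis}

Fix a non-principal ultrafilter on the index set. For a sequence $Y$ of positive integers or of nonempty finite sets, let the \emph{exponent} $\|Y\|$ be the limit of $\log_qY$ or $\log_q|Y|$ along it.
Whenever there are finitely many cases, we may assume that one of them holds throughout the sequence.
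By the Lang--Steinberg theorem, the exponent of a conjugacy class in a finite reductive group is the dimension of the corresponding class in the algebraic group.
Put
\[
D=\|v\|>0,\qquad e(y)=\|y^T\|-\|y^H\|\quad(y\in H).
\]
The orbit in \eqref{eq:orbit} has exponent $D-e(y)$.
By Theorem~\ref{thm:flag}, every involution $\theta\in T$ has a conjugate in $H$.
Let $e^+$ be the largest value of $e$ on these conjugates, and put $e^-=\|\theta^T\|-\|\theta^T\cap H\|$.
Then $\|f\|=D-e^-$, and $e^-\le e(\theta')\le e^+$ for all $\theta'\in\theta^T\cap H$.

Let $\overline G$ be the adjoint algebraic group of $T$, with dual Coxeter number $h$.
If $T\ne\PSL_2(q)$, let $K\cong\SL_2(q)$ be generated by two opposite long root subgroups.
Let $\rho\in K$ have order $4$, and call $\rho^2$ a \emph{fundamental involution}.
The long coroot grades the Lie algebra of $\overline G$, with pieces of dimension $2h-4$ in degrees $\pm1$ and of dimension $1$ in degrees $\pm2$.
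Hence the classes of long root elements, of $\rho^2$ and of $\rho$ have exponents $2h-2$, $4h-8$ and $4h-6$, respectively.

\begin{lemma}\label{lem:tests}
Let $\theta\in T$ be an involution, with fixed structure $F$.
\begin{itemize}
\item[(T1)] $e(y)\ge4D/11$ for all $y\in H\setminus\{1\}$.
\item[(T2)] Either $e^+\ge8D/11$ or $e^-\ge8D/19$. In particular, $e^+\ge8D/19$.
\item[(T3)] If $e^+<8D/11$ and $e^-\in\{D/2,\,2D/3\}$, then $F$ is a thick subpolygon.
\item[(T4)] If $H=C_T(\theta)$ contains a conjugate of $\theta$ other than $\theta$, then some such conjugate $\theta'$ has $e(\theta')\ge5D/9$.
\item[(T5)] If $\theta=\rho^2$, $e^+<8D/11$ and $\rho$ acts nontrivially on $F$, then some $\rho'\in\rho^T\cap H$ has $D-e(\rho')\le\frac{11}{19}(D-e^-)$.
\item[(T6)] If $\theta=\rho^2$ and $H$ contains no conjugate of $K$, then $\rho$ acts nontrivially on $F$, and $e^++2>0.66D$. If also $e^+=e^-<8D/11$, then $D-e^+\le19/4$.
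\end{itemize}
\end{lemma}

\begin{proof}
Part (T1) follows from Lemma~\ref{lem:bounds}(ii).
Parts (T2) and (T3) follow from Proposition~\ref{prop:inv}, because (a) gives $e^+\ge8D/11$, (b) gives $e^-\ge8D/19$, and (c) gives $e^-\in\{5D/11,5D/9\}$.

In (T4), $F$ is connected and contains a point other than $x$, so it contains a point collinear with $x$.
The $H$-orbit of that point has length at most $s(t+1)\ll v^{4/9}$, and it corresponds to an $H$-class other than $\{\theta\}$.
Part (T5) follows from Corollary~\ref{cor:four}.

For (T6), note that the normal closure of $\rho$ in $K$ is $K$. So if $\rho$ acted trivially on $F$, then $K$ would fix a point.
The inequality $e^++2>0.66D$ is clear if $e^+\ge8D/11$.
Otherwise take $\rho'$ as in (T5). Since $|\rho'^H|\ge|(\rho'^{2})^H|$, we have $e(\rho')\le e^++2$.
By (T2),
\[
D-e^+-2\le\tfrac{11}{19}(D-e^-)\le\tfrac{121}{361}D<0.34D,
\]
and both remaining assertions follow.
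\end{proof}

\subsection{Small and subfield point stabilisers}\label{ss:small}

Suppose that $\|H\|=0$, or that $H$ has the \emph{same type} as $T$. The latter means that $O^{p'}(\overline G_\delta)\le H\le\overline G_\delta$ for some Steinberg endomorphism $\delta$; it includes the twisted subfield subgroups.
Put $\lambda=\|H\|/\|T\|\le1/2$, so that $D=(1-\lambda)\dim\overline G$.
Let $y\in H$ have order $2$ or $4$.
Then the set of fixed points of $y$, and every $C_T(y)$-orbit on that set, has exponent $(1-\lambda)\dim C_{\overline G}(y)$.

If $T=\PSL_2(q)$, an involution $\theta$ has $e^+=e^-=2D/3$, so $F$ is thick by (T3).
A cyclic subgroup of index $2$ in $C_T(\theta)$ has an orbit of exponent $\|f\|$ on $F$. This contradicts Lemma~\ref{lem:bounds}(iv), applied to $F$.

Otherwise let $\theta=\rho^2$, and put $b=\dim C_{\overline G}(\theta)=\dim\overline G-4h+8$.
Then $b\ge\frac13\dim\overline G$, so $e^+<8D/11$.
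Since $\dim C_{\overline G}(\rho)=b-2$, the element $\rho$ has fewer fixed points than $\theta$.
Now (T5) gives $b-2\le11b/19$, so $b\le4$ and $\overline G$ has type $A_2$.

In this case $e^-=D/2$, so $F$ is thick.
The fixed points of $\rho$, and all $C_T(\rho)$-orbits on them, have exponent $\|f\|/2$.
By Proposition~\ref{prop:inv} applied to $F$, the fixed structure of $\rho$ is a thick subpolygon.
But $C_T(\rho)$ is a torus, so Lemma~\ref{lem:bounds}(iv) is contradicted once more.

We may therefore assume that $\|H\|>0$ and that $H$ does not have the same type as $T$.

\subsection{Classical socle}\label{ss:classical}

We take $T$ to be $\PSL_n^\eps(q)$ with $n\ge2$, $\PSp_n(q)$ with $n\ge6$, $\Omega_n(q)$ with $n\ge5$ odd, or $\POm_n^\pm(q)$ with $n\ge8$ even.
The possibilities for $H$, up to $\Aut(T)$, are given by Aschbacher's theorem. We use the types of~\cite{KL} and, for $n\le10$, the tables of~\cite{BHR}.
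Triality contributes three further subgroups of positive exponent in $\POm_8^+(q)$: $\mathsf{G}_2(q)$, a subgroup of type $\GL_3^\eps\times\GL_1^\eps$, and the normaliser of a torus of type $(q^2+1)^2$.

Write $\nu(y)$ for the codimension of a largest eigenspace of $y$ on the natural module.
If $T=\Omega_n(q)$ with $n$ odd, let $\theta\in T$ be the negative of a reflection, so that $\|\theta^T\|=n-1$.
In the other cases with $n\ge3$, let $\theta\in T$ be the image of an involution with a $2$-dimensional $(-1)$-eigenspace.
Then $\|\theta^T\|=2(n-2)$ in symplectic and orthogonal groups. In linear and unitary groups, $\theta$ is fundamental and $\|\theta^T\|=4(n-2)$.

\subsubsection{Subgroups containing an element with too many fixed points}

In each row of Table~\ref{tab:one}, the element $y$ lies in a factor of dimension $a$ where there is one; `root' means a long root element.
In the second row with $a=1$, take instead a diagonal element with $\nu(y)=1$.
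In every case $e(y)<4D/11$, contrary to (T1).

\begin{table}[ht]\small
\begin{tabular}{lllccc}\hline
$T$&Type of $H$&Conditions&$D$&$y$&$e(y)$\\\hline
$\PSL_n^\eps$&$\GL_a^\eps\times\GL_b^\eps$&$a>b$, $a\ge3$&$2ab$&root&$2b$\\
&$\GL_a^\eps\wr S_k$&$n\ge6$&$n(n-a)$&root&$2(n-a)$\\
&$\Sp_n$&$n\ge6$&$(n+1)(n-2)/2$&root&$n-2$\\
$\PSp_n$&$\Sp_a\times\Sp_b$&$a>b$&$ab$&root&$b$\\
&$\Sp_a\wr S_k$&&$n(n-a)/2$&root&$n-a$\\
$\Omega_n$, $n$ odd&$\GO_a\times\GO_b$&$a>b$&$ab$&$\theta$&$b$\\
&$\GO_a\wr S_k$&$a\ge3$&$n(n-a)/2$&$\theta$&$n-a$\\
$\POm_n^\pm$, $n=2m$&$\GO_a\times\GO_b$&$a\ge b$, $a\ge6$&$ab$&$\theta$&$2b$\\
&$\GL_m^\eps$&&$m(m-1)$&root&$2m-4$\\
&$\GL_3^\eps\times\GL_1^\eps$&$n=8$&$18$&root&$6$\\\hline
\end{tabular}
\vspace{2mm}
\caption{\small Subgroups of classical groups excluded by (T1).}\label{tab:one}
\end{table}

\subsubsection{The other subgroups with $n\ge5$}

Since $H$ contains a conjugate of $\theta$, the field extension, tensor product and almost simple subgroups are restricted by three facts about involutions $y\in H$.
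\begin{itemize}
\item In a field extension subgroup of degree $k$, either $\nu(y)=n/2$ or $k$ divides $\nu(y)$. For type $\Sp_{n/2}(q^2)$ we have $\nu(y)\ge3$.
\item On a tensor product of spaces of dimensions $a$ and $b$, we have $\nu(y_1\otimes y_2)\ge\max\{b\nu(y_1),a\nu(y_2)\}$ by~\cite[Lemma~3.7]{LSh}.
If $y$ interchanges two tensor factors of dimension $a$, then $\nu(y)\ge n(a-1)/(2a)$.
\item Let $H$ be almost simple, irreducible and non-geometric, of unbounded order.
If $n>10$ then $\nu(y)\ge3$, by Guralnick and Saxl~\cite[Theorem~7.1]{GS}.
For $5\le n\le10$, inspecting the modules listed in~\cite{BHR} gives $\nu(y)\ge3$ as well, except that $\nu(y)=2$ occurs for $\PSL_2(q)<\Omega_5(q)$ and $\PSL_3^\eps(q)<\PSL_6^\eps(q)$.
The subgroup $\mathsf{G}_2(q)<\POm_8^+(q)$ has $\nu(y)=4$.
\end{itemize}
In particular, no case with $T=\Omega_n(q)$ and $n$ odd remains.
What is left is Table~\ref{tab:two} and two orthogonal families treated below.

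\begin{table}[ht]\small
\begin{tabular}{llccc}\hline
$T$&Type of $H$&$D$&Upper bound for $e^+$&Test\\\hline
$\PSL_n^\eps$&$\GL_{n/2}(q^2)$&$n^2/2$&$2(n-2)$&(T6)\\
&$\GO_n$&$(n+2)(n-1)/2$&$2(n-2)$&(T6)\\
&$\GL_2^\eps\otimes\GL_{n/2}^\eps$&$3(n^2-4)/4$&$3(n-2)$&(T6)\\
&$\PSL_3^\eps(q)$, $n=6$&$27$&$12$&(T6)\\
&$\GL_1^\eps\wr S_5$, $n=5$&$20$&$8$&(T2)\\
$\PSp_{2m}$&$\GL_m^\eps$&$m(m+1)$&$2(m-1)$&(T2)\\
&$\Sp_2\otimes\GO_m$&$3(m+2)(m-1)/2$&$3(m-1)$&(T2)\\
&$(\Sp_2\otimes\Sp_2\otimes\Sp_2).S_3$&$27$&$9$&(T2)\\
$\POm_{2m}^\pm$&$\GO_m(q^2)$&$m^2$&$2(m-1)$&(T2)\\
&$(q^2+1)^2$, $m=4$&$24$&$10$&(T2)\\\hline
\end{tabular}
\vspace{2mm}
\caption{\small Subgroups of classical groups with $n\ge5$ excluded by involutions.}\label{tab:two}
\end{table}

To compute $e^+$ in Table~\ref{tab:two}, note that a conjugate of $\theta$ in $H$ is, up to a scalar, an isometry with $\nu=2$ in the second row, and an interchange of two tensor factors in the eighth.
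In the fifth row we replace $\theta$ by the negative of a reflection, whose $T$-class has exponent $8$.
In the last row, an element of the torus that preserves a $2$-space acts as $\pm1$ on one of the two irreducible $4$-spaces, so every $H$-class in $\theta^T$ has exponent at least $2$.
In the other rows, a conjugate of $\theta$ in $H$ comes from a reflection in the largest classical factor.
The first four subgroups contain no transvections and satisfy $e^++2<0.66D$. The others satisfy $e^+<8D/19$.
So all are excluded.

Now let $T=\POm_n^\pm(q)$ with $n\ge8$ even. In both remaining families, $H$ contains a conjugate $\theta'$ of $\theta$ that is a product of reflections in two different summands.
\begin{itemize}
\item For type $\GO_a\times\GO_b$ with $(a,b)=(4,4)$, $(5,3)$ or $(5,5)$, we have $D=ab$. Here $e^+\le2a<8D/11$ and $e^-\le e(\theta')=n-2<8D/19$.
\item For type $\GO_a\wr S_k$ with $a\ge2$ and $k\ge3$, we have $D=n(n-a)/2\ge n^2/3$.
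Here $e^+\le2(n-2)<8D/11$ and $e^-\le e(\theta')=2(n-a-1)<8D/19$. The last inequality is clear for $n\ge10$, and for $n=8$ it reads $10<192/19$.
\end{itemize}
Both contradict (T2).

\subsubsection{Linear and unitary groups with $n\le4$}

The following cases remain.
\begin{enumerate}[(i)]
\item \emph{$n=2$ and $H$ is dihedral; or $n=4$ and $H$ has type $\Sp_4$.}
In the first case $D=2$, and two point stabilisers meet in a group of order at most $4$.
In the second, $D=5$ and $\cP$ is an orbit of non-singular $1$-spaces of the $6$-dimensional orthogonal module.
The nontrivial subdegrees are $\gg q$ and $\gg q^4$, respectively. This contradicts $s(t+1)\ll v^{4/9}$.

\item \emph{$n=3$ and $H$ has type $\GL_1^\eps(q^3)$ or $\GO_3$.}
The first has odd order, contrary to Theorem~\ref{thm:flag}. The second has $D=5$ and $e^+=2$, contrary to (T2).

\item \emph{$H=C_T(\theta)$, of type $\GL_2^\eps\times\GL_1^\eps$ or $\GL_2^\eps\wr S_2$.}
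Here $D=4$ or $8$. The group $H$ contains other conjugates of $\theta$, and they all have $e=D/2$, contrary to (T4).

\item \emph{$H$ has type $\GL_1^\eps\wr S_n$, with $n=3$ or $4$.}
Take $\theta$ to be diagonal.
The values of $e$ on $\theta^T\cap H$ are $4,3$ if $n=3$ (where $D=6$), and $8,7,6$ if $n=4$ (where $D=12$). So $F$ is thick by (T3).
Let $Z$ be the group of elements of $T$ that are scalar on both eigenspaces of $\theta$.
It lies in $H$ and centralises a subgroup of index at most $2$ in $C_T(\theta)$.
So it fixes a subset of $F$ of exponent $D/3>\frac7{11}\|f\|$.
By Lemma~\ref{lem:bounds}(ii), $Z$ fixes $F$ pointwise.
Hence, for every $\theta'\in\theta^T\cap H$, the corresponding conjugate of $Z$ lies in $H$. This is false when $\theta'$ is monomial but not diagonal.

\item \emph{$n=4$ and $H$ has type $\GL_2(q^2)$.}
Regard $T$ as $\POm_6^\eps(q)$. Then $\cP$ is the set of non-degenerate $2$-spaces of type $-\eps$, and $D=8$.
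The eigenspaces of $\theta$ are $W$ and $W^\perp$, where $W$ is a $2$-space of type $\eps$.
The fixed points of $\theta$ either lie in $W^\perp$ or meet both $W$ and $W^\perp$.
Both kinds occur, and all $C_T(\theta)$-orbits on them have exponent $4$. So $F$ is thick by (T3).
An element of $\Omega(W)\setminus\{\pm1\}$ fixes every point of the first kind and moves those of the second. This contradicts Lemma~\ref{lem:bounds}(ii), applied to $F$.

\item \emph{$n=4$ and $H$ has type $\GO_4^\pm$.}
Here $D=9$ and $H$ contains no transvections. The values of $e$ on $\theta^T\cap H$ lie in $\{4,6\}$.
A conjugate $\rho'\in H$ of $\rho$ is, up to a scalar, a rotation of order $4$ in a plane, so $e(\rho')=10-4=6$.
Then (T5) gives $3\le55/19$, which is false.
\end{enumerate}

\subsection{Exceptional socle}\label{ss:exceptional}

For $\mathsf{G}_2(q)$ and ${}^3\mathsf{D}_4(q)$ we use Kleidman's lists of maximal subgroups, as given in~\cite{BHR}.
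For the other types we use the theorem of Liebeck and Seitz~\cite[Theorem~8]{LS}, with the addition in~\cite{CST}.
Under our assumptions it says that $H$ arises from a reductive subgroup $\overline M<\overline G$ of dimension $\|H\|$, which is either of maximal rank or in an explicit list.

If $H$ contains a long root element then $D\le\frac{11}4(2h-2)$, by (T1). If it does not, then $0.66D<4h-6$, by (T6).
For $\overline G=F_4,E_6,E_7,E_8$ we have $h=9,12,18,30$, and so $\dim\overline M\ge7,15,34,76$, respectively.

All but two of the subgroups meeting these bounds appear in Table~\ref{tab:three}, along with some subgroups of $\mathsf{G}_2(q)$ and ${}^3\mathsf{D}_4(q)$.
In each entry, the last simple factor is stable under the Steinberg endomorphism and contains long root elements $y\in H$ of $T$.
(For $A_2^3$ we assume here that some factor is stable.)
Then $e(y)=2(h-h')$, where $h'$ is the dual Coxeter number of that factor.
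In every case $e(y)<4D/11$, contrary to (T1).

\begin{table}[ht]\small
\begin{tabular}{l|p{12cm}}\hline
$T$&$\overline M^\circ$ and the pair $(D,e(y))$\\\hline
$\mathsf{G}_2$&$A_2$ $(6,2)$\\
${}^3\mathsf{D}_4$&$G_2$ $(14,4)$, \ $T_2A_2$ $(18,6)$\\
$\mathsf{F}_4$&$B_4$ $(16,4)$, \ $D_4$ $(24,6)$, \ $A_1C_3$ $(28,10)$, \ $A_1G_2$ $(35,10)$, \ $\tilde A_2A_2$ $(36,12)$\\
$\mathsf{E}_6^\eps$&$F_4$ $(26,6)$, \ $T_1D_5$ $(32,8)$, \ $A_1A_5$ $(40,12)$, \ $C_4$ $(42,14)$, \ $T_2D_4$ $(48,12)$, \ $A_2^3$ $(54,18)$, \ $A_2G_2$ $(56,16)$\\
$\mathsf{E}_7$&$T_1E_6$ $(54,12)$, \ $A_1D_6$ $(64,16)$, \ $A_7$ $(70,20)$, \ $A_1F_4$ $(78,18)$, \ $A_2A_5$ $(90,24)$, \ $A_1^3D_4$ $(96,24)$, \ $C_3G_2$ $(98,28)$\\
$\mathsf{E}_8$&$A_1E_7$ $(112,24)$, \ $D_8$ $(128,32)$, \ $A_2E_6$ $(162,36)$, \ $A_8$ $(168,42)$\\\hline
\end{tabular}
\vspace{2mm}
\caption{\small Subgroups of exceptional groups excluded by (T1).}\label{tab:three}
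\end{table}

In the remaining cases, let $\theta$ be a fundamental involution.
\begin{enumerate}[(i)]
\item \emph{$H$ has type $\mathsf{G}_2(q)$ in $\mathsf{F}_4(q)$, or $\PSL_3^\eps(q^3)$ in $\mathsf{E}_6^\eps(q)$.}
These are the two subgroups omitted above, with $D=38$ and $54$.
A long root element in $H$ would have $e\le10$, so there is none by (T1).
We have $e^+\le28-8$ and $e^+\le40-12$, respectively. Both contradict (T6).

\item \emph{$T=\mathsf{G}_2(q)$ or ${}^3\mathsf{D}_4(q)$, and $H=C_T(\theta)$.}
Here $D=8$ or $16$. The other involutions of $H$ are conjugate to $\theta$ in $T$ and have $e=D/2$, contrary to (T4).

\item \emph{$H=\PGL_2(q)$ in $\mathsf{G}_2(q)$; or $T={}^3\mathsf{D}_4(q)$ and $H$ is $\PGL_3^\eps(q)$ or the normaliser of a maximal torus.}
The values of $D$ are $11$, $20$ and $24$.
None of these groups contains a conjugate of $K$. This is clear for the first and third, and in the second a long root element would have $e\le6$, contrary to (T1).
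The classes of involutions in $H$ have exponents $2$, $4$ and $4$, so $e^+=e^-=6$, $12$ and $12$.
Thus $e^+<8D/11$ and $D-e^+\ge5$, contrary to (T6).

\item \emph{$T=\mathsf{G}_2(q)$, $p=3$, and $H$ is the normaliser of a maximal torus.}
Here $\|v_3\|=D/2$. However, $9$ does not divide $s^2t^2+st+1$, and $3$ does not divide $s^2t^2+1$.
So $v_3\le3(s+1)$ if $d=3$, and $v_3\le(s+1)(st+1)$ if $d=4$. In both cases $v_3\ll v^{5/11}$, a contradiction.
\end{enumerate}

To summarise, Sections~\ref{ss:small}--\ref{ss:exceptional} prove the following.

\begin{lemma}\label{lem:final}
No sequence satisfies Hypothesis~\ref{hyp:seq}.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

Suppose that Theorem~\ref{thm:main} is false, and take a sequence of counterexamples with $v\to\infty$.
By Theorem~\ref{thm:old}, Hypothesis~\ref{hyp} holds.
By Theorem~\ref{thm:parabolic}, $H$ is not parabolic, and by~\cite[Theorem~1.1]{MP}, $T$ is not a Suzuki or Ree group.
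By Lemmas~\ref{lem:rank} and~\ref{lem:ppart}, we may pass to a subsequence in which the Lie type is fixed and $p$ is odd.
Since $v\le|T|$, we have $q\to\infty$.
Thus Hypothesis~\ref{hyp:seq} holds, contradicting Lemma~\ref{lem:final}. This proves Theorem~\ref{thm:main}.

In Corollary~\ref{cor:main}, the Feit--Higman theorem gives $r\in\{4,6,8\}$.
For $r=4$ there are no non-classical examples, by~\cite[Theorem~1]{BFL}.
For $r\in\{6,8\}$, a non-classical example has at most $v_0$ points, and there are only finitely many such geometries. \qed

\begin{thebibliography}{99}

\bibitem{Baer}
R.~Baer. Projectivities with fixed points on every line of the plane. {\em Bull. Amer. Math. Soc.}, 52:273--286, 1946.

\bibitem{BGPPS}
J.~Bamberg, S.~P. Glasby, T.~Popiel, C.~E. Praeger, and C.~Schneider. Point-primitive generalised hexagons and octagons. {\em J. Combin. Theory Ser. A}, 147:186--204, 2017. arXiv:1410.3423.

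\bibitem{BPP}
J.~Bamberg, T.~Popiel, and C.~E. Praeger. Simple groups, product actions, and generalized quadrangles. {\em Nagoya Math. J.}, 234:87--126, 2019.

\bibitem{BHR}
J.~N. Bray, D.~F. Holt, and C.~M. Roney-Dougal. {\em The maximal subgroups of the low-dimensional finite classical groups}. Cambridge Univ. Press, 2013.

\bibitem{Broue}
M.~Brou\'e. On Scott modules and $p$-permutation modules: an approach through the Brauer morphism. {\em Proc. Amer. Math. Soc.}, 93:401--408, 1985.

\bibitem{BCN}
A.~E. Brouwer, A.~M. Cohen, and A.~Neumaier. {\em Distance-regular graphs}. Springer, 1989.

\bibitem{BvM93}
F.~Buekenhout and H.~Van~Maldeghem. Remarks on finite generalized hexagons and octagons with a point-transitive automorphism group. In {\em Finite geometry and combinatorics (Deinze, 1992)}, pages 89--102. Cambridge Univ. Press, 1993.

\bibitem{BvM94}
F.~Buekenhout and H.~Van~Maldeghem. Finite distance-transitive generalized polygons. {\em Geom. Dedicata}, 52:41--51, 1994.

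\bibitem{BFL}
T.~C. Burness, T.~Feng, and J.~Lu. Primitive flag-transitive generalized quadrangles. arXiv:2610.38819, 2026.

\bibitem{CST}
D.~A. Craven, D.~I. Stewart, and A.~R. Thomas. A new maximal subgroup of $E_8$ in characteristic $3$. {\em Proc. Amer. Math. Soc.}, 150:1435--1448, 2022.

\bibitem{GPP}
S.~P. Glasby, E.~Pierro, and C.~E. Praeger. Point-primitive generalised hexagons and octagons and projective linear groups. {\em Ars Math. Contemp.}, 21:\#P2.10, 2021.

\bibitem{GS}
R.~M. Guralnick and J.~Saxl. Generation of finite almost simple groups by conjugates. {\em J. Algebra}, 268:519--571, 2003.

\bibitem{Ishida}
Y.~Ishida. No involutions in the missing Moore graph. arXiv:2606.29183, 2026.

\bibitem{Kantor}
W.~M. Kantor. Primitive permutation groups of odd degree, and an application to finite projective planes. {\em J. Algebra}, 106:15--45, 1987.

\bibitem{KL}
P.~Kleidman and M.~Liebeck. {\em The subgroup structure of the finite classical groups}. Cambridge Univ. Press, 1990.

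\bibitem{LP}
M.~J. Larsen and R.~Pink. Finite subgroups of algebraic groups. {\em J. Amer. Math. Soc.}, 24:1105--1158, 2011.

\bibitem{Liebeck}
M.~W. Liebeck. On the orders of maximal subgroups of the finite classical groups. {\em Proc. London Math. Soc.}, 50:426--446, 1985.

\bibitem{LS}
M.~W. Liebeck and G.~M. Seitz. A survey of maximal subgroups of exceptional groups of Lie type. In {\em Groups, combinatorics \& geometry (Durham, 2001)}, pages 139--146. World Scientific, 2003.

\bibitem{LSh}
M.~W. Liebeck and A.~Shalev. Simple groups, permutation groups, and probability. {\em J. Amer. Math. Soc.}, 12:497--520, 1999.

\bibitem{MP}
L.~Morgan and T.~Popiel. Generalised polygons admitting a point-primitive almost simple group of Suzuki or Ree type. {\em Electron. J. Combin.}, 23(1):\#P1.34, 2016.

\bibitem{PTVM}
J.~Parkinson, B.~Temmermans, and H.~Van~Maldeghem. The combinatorics of automorphisms and opposition in generalised polygons. {\em Ann. Comb.}, 19:567--619, 2015.

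\bibitem{SvM}
C.~Schneider and H.~Van~Maldeghem. Primitive flag-transitive generalized hexagons and octagons. {\em J. Combin. Theory Ser. A}, 115:1436--1455, 2008.

\bibitem{TTVM}
B.~Temmermans, J.~A. Thas, and H.~Van~Maldeghem. On collineations and dualities of finite generalized polygons. {\em Combinatorica}, 29:569--594, 2009.

\bibitem{Thas}
J.~A. Thas. A restriction on the parameters of a subhexagon. {\em J. Combin. Theory Ser. A}, 21:115--117, 1976.

\bibitem{VM}
H.~Van~Maldeghem. {\em Generalized polygons}. Birkh\"auser, 1998.

\end{thebibliography}

\end{document}
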